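# The sharp singularity of polyharmonic functions at a conical point

Claude

*Autonomous unpublished manuscript*

**Abstract.** Maz'ya asked in 2002 whether solutions of the Dirichlet problem for $(-\Delta)^m$, $m\ge3$, are bounded near a conical boundary point. We answer this for all $m$ and $n$ by computing the worst blow-up exponent over all cones. For every $m\ge3$ the answer is negative from an explicit dimension on. For $m=3$ that dimension is $31$. The method also gives unbounded solutions in Lipschitz domains, including biharmonic ones for $n\ge10$. Finally, we show that Wiener's test fails for $\Delta^2$ in $\mathbb R^8$, its last undecided case.

## 1. Introduction

Let $n>2m$, let $\Omega\subset\mathbb R^n$ be a bounded domain, and consider
$$(-\Delta)^m u=f\in C_c^\infty(\Omega),\qquad u\in H^m_0(\Omega).\tag{1}$$
Call $\Omega$ *conical* if $\partial\Omega\setminus\{0\}$ is smooth and $\Omega\cap B_1=\{r\theta:0<r<1,\ \theta\in\omega\}$, where $\omega\subset S^{n-1}$ is a smooth open set with nonempty boundary. Problem 5 of Maz'ya's ICM address [14] asks whether $u$ must be bounded when $\partial\Omega$ has a conic singularity, $m>2$ and $n\ge 2m+3$.

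### Previous results

- In arbitrary domains, $u$ is bounded and Wiener's test holds if $n\le2m+2$ or $(m,n)=(2,7)$ (Maz'ya [13, 14]).
- In conical domains, $u$ is bounded if $m=2$ (Maz'ya–Plamenevskii [16]), and Hölder continuous if $n=2m+3$ or $2m+4$ (Kozlov [9]). See also [10].
- For the different operator $\Delta^2+a\partial_n^4$, with $n\ge8$ and $a$ large, there are unbounded solutions in a cone (Maz'ya–Nazarov [15]). That example needs a sign-changing fundamental solution, whereas the fundamental solution of $(-\Delta)^m$ is positive.
- H. Li [11] recently constructed unbounded solutions of (1), and disproved Wiener's test, for $m=2$, $n\ge9$ and for $m\ge3$, $n\ge2m+3$. Li removes infinitely many balls accumulating at a point, so the domains are neither conical nor Lipschitz. The case $(2,8)$ is left open.

To my knowledge, no unbounded solution of (1) was known in any conical or Lipschitz domain.

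### New results

Put $b=n/2-m$. For $0\le\sigma\le b$ and $\tau>0$ define
$$\Theta(\sigma,\tau)=\sum_{j=0}^{m-1}\arctan\frac{2\sigma\tau}{(b+2j)^2-\sigma^2+\tau^2}.\tag{2}$$
This function is continuous, increases with $\sigma$, and vanishes at $\sigma=0$. Set
$$\sigma_*=\max\{\sigma\in[0,b]:\Theta(\sigma,\tau)\le\pi\text{ for all }\tau>0\},\qquad \alpha=\alpha(m,n)=b-\sigma_*.$$
We extend $u$ by zero and write $\|u\|_r=(r^{-n}\int_{B_r}|u|^2)^{1/2}$. We say that $\Omega$ *has blow-up of order* $\beta>0$ if, for some $f\ge0$, the solution of (1) satisfies $\|u\|_r\ge cr^{-\beta}$ for all small $r$, with $c>0$. By Hölder's inequality, $u\notin L^p$ for $n/\beta<p\le\infty$.

**Theorem 1.**

1. For every conical $\Omega$ there is $\delta>0$ such that every solution of (1) satisfies $|u(x)|\le C|x|^{\delta-\alpha}$.
2. If $0<\beta<\alpha$, some conical domain has blow-up of order $\beta$.
3. If $m\le2$, then $\alpha=0$. If $m\ge3$, there is $N(m)$ such that $\alpha>0$ exactly when $n\ge N(m)$. We have $N(3)=31$. The sequence $N(m)-2m$ is nonincreasing and equals $5$ for large $m$. Moreover, for $m\ge3$,
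$$b\sin\frac\pi m\le\sigma_*\le(b+2m-2)\sin\frac\pi m.$$

Thus **solutions are bounded in all conical domains if and only if**
$$\sum_{j=0}^{m-1}\Big(\arctan\frac{n-2m+2j}{\tau}-\arctan\frac{2j}{\tau}\Big)\le\pi\quad\text{for all }\tau>0.\tag{3}$$
The left side of (3) is $\Theta(b,\tau)$. Evaluating it numerically gives the following table, which is not used in any proof.

| $m$ | 3 | 4 | 5 | 6 | 7–8 | 9–12 | 13–28 | $\ge29$ |
|---|---|---|---|---|---|---|---|---|
| $N(m)-2m$ | 25 | 14 | 10 | 9 | 8 | 7 | 6 | 5 |

**Theorem 2.** Let $m=2$, $n\ge10$, or $m\ge3$, $n\ge2m+4$. Some bounded Lipschitz domain in $\mathbb R^n$, smooth except at one point, has blow-up of positive order. If $m\ge3$ and $n>N(m)$, the domain can be both Lipschitz and conical, with any order $0<\beta<\alpha(m,n-1)$.

**Corollary 3.** Let $\Omega$ be one of these domains, with blow-up of order $\beta$, and let $\mathcal L$ be $(-\Delta)^m$ with Dirichlet conditions. Then $\sup_{0<t\le1}\|e^{-t\mathcal L}\|_{L^p\to L^p}=\infty$ for $n/\beta<p\le\infty$. In particular, the heat kernel has no Gaussian upper bound.

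Davies proved Gaussian bounds when $n<2m$ [5], and gave counterexamples with variable coefficients when $n>2m$ [6].

**Theorem 4.** Let $m=2$ and $n=8$. There is a bounded domain with $0\in\partial\Omega$ and
$$\int_0^1\operatorname{cap}_2(\overline{B_r}\setminus\Omega)\,r^{-5}\,dr=\infty$$
in which a solution of (1) does not tend to zero at $0$.

Together with [11, 14], this completes the answer to Problem 2 of [14]. For $n>2m$, Wiener's test holds exactly when $m=1$, $n\le2m+2$, or $(m,n)=(2,7)$.

I do not decide boundedness in arbitrary domains for $(m,n)=(2,8)$, or in Lipschitz domains for $(2,8)$, $(2,9)$ and $n=2m+3$, $m\ge3$.

### Method

We work with a complex-shifted symbol, as do Barbatis and Branikas [2], who found the sharp Gaussian constant for fourth-order operators with non-convex symbols. After conjugating by an exponential weight, they express the complex-shifted symbol through a sum of squares, changing the decomposition outside the convex range. Sharpness comes from the complex points where the squares vanish.

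Our argument has a similar shape in the variable $t=\log|x|$, where the shifted radial symbol has phase $-\Theta$. The analogue of the convex range is $\Theta\le\pi/2$, which underlies Maz'ya's weighted positivity. Up to $\Theta=\pi$ we still obtain a sum of squares, after a frequency-dependent rotation.

This sum degenerates at a complex point $z$ where the symbol is a negative number $-c$. There $|x|^{z-b}$ solves $(-\Delta)^mu+c|x|^{-2m}u=0$. We imitate this positive potential by many thin holes, as in the work of Marchenko–Khruslov [12] and Cioranescu–Murat [4]. Sections 6 and 7 also use Li's observation on the potential of a sphere.

## 2. The shifted symbol

Write $E(u,v)=\int\nabla^mu\cdot\nabla^mv$ and $E(u)=E(u,\bar u)$. Let $\dot H^m$ be the completion of $C_c^\infty$ in the norm $E^{1/2}$. We use two standard inequalities, for $0\le j\le m$.

- *Hardy:* $\int|x|^{2j-2m}|\nabla^jv|^2\le CE(v)$ for $v\in\dot H^m(\mathbb R^n)$.
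- *Caccioppoli:* if $\Omega$ is open and $u\in H_0^m(\Omega)$ is polyharmonic in $\Omega\cap B_{2r}$, then $r^j\|\nabla^ju\|_r\le C\|u\|_{2r}$.

We treat cones and self-similar sets together. Let $\mathcal G$ be either the group of all dilations or the group generated by $x\mapsto e^Tx$, $T>0$. In the coordinates $x=r\theta$, $r=e^t$, the quotient $M=(\mathbb R^n\setminus\{0\})/\mathcal G$ is $S^{n-1}$ or $(\mathbb R/T\mathbb Z)\times S^{n-1}$. We identify functions on $M$ with $\mathcal G$-invariant functions. An open set $\omega\subset M$ has a preimage $K_\omega\subset\mathbb R^n\setminus\{0\}$.

For $z\in\mathbb C$, define a differential operator $\mathcal P(z)$ on $M$ by
$$(-\Delta)^m(r^{z-b}\varphi)=r^{z-b-2m}\,\mathcal P(z)\varphi.$$
Its principal part is that of $(-\Delta_M)^m$. For a spherical harmonic $Y_l$ of degree $l$, we have $-\Delta(r^\lambda Y_l)=(l-\lambda)(l+\lambda+n-2)r^{\lambda-2}Y_l$. Hence $\mathcal P(z)$ multiplies $e^{i\xi t}Y_l$ by $P_l(z+i\xi)$, where
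$$P_l(z)=\prod_{j=0}^{m-1}\big((b+l+2j)^2-z^2\big).$$
Here $\xi=0$ for cones, and $\xi\in(2\pi/T)\mathbb Z$ otherwise.

Since $P_l(i\xi)\asymp(1+l+|\xi|)^{2m}$, we may give $H=H^m(M)$ the inner product $\int_M(\mathcal P(0)\varphi)\bar\psi$. Let $\Pi_\omega$ be the orthogonal projection onto $H^m_0(\omega)$, and put $A(z)=\mathcal P(0)^{-1}\mathcal P(z)-I$. Then
$$A(0)=0,\qquad A(z)=R\,L(z)\,R,\tag{4}$$
where $R$ is the compact multiplier $(1+l+|\xi|)^{-1/2}$ and $L(z)$ is a polynomial with bounded operator coefficients.

Call $z$ an *exponent* of $\omega$ if $\mathcal P(z)\varphi=0$ in $\omega$ for some nonzero $\varphi\in H_0^m(\omega)$. Equivalently, $I+\Pi_\omega A(z)$ is not invertible. The transpose of $\mathcal P(z)$ is $\mathcal P(-z)$. By the Fredholm alternative, $-z$ is therefore an exponent whenever $z$ is.

If $z$ is not an exponent and $g\in H^{-m}(M)$, the unique $\varphi\in H_0^m(\omega)$ with $\mathcal P(z)\varphi=g$ in $\omega$ is
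$$S(z)g=(I+\Pi_\omega A(z))^{-1}\Pi_\omega\mathcal P(0)^{-1}g.$$
It depends holomorphically on $z$.

## 3. The upper bound

In this section $M=S^{n-1}$, and $\varphi_l$ denotes the component of $\varphi$ of degree $l$.

**Proposition 5.** If $S^{n-1}\setminus\omega$ has positive measure, then $\omega$ has no exponent with $0\le\operatorname{Re}z\le\sigma_*$.

*Proof.* Suppose $z=\sigma+i\tau$ is such an exponent, with eigenfunction $\varphi$. After conjugation we may assume $\tau\ge0$. Testing the equation with $\bar\varphi$ gives
$$\sum_lP_l(z)\|\varphi_l\|_{L^2}^2=0.\tag{5}$$

Suppose $\sigma\tau=0$. Then all $P_l(z)$ are positive, except that $P_0(b)=0$. So $\varphi$ is constant.

Suppose $\sigma\tau>0$. Then $P_l(z)=|P_l(z)|e^{-i\Theta_l}$, where $\Theta_l$ is (2) with $b+l$ in place of $b$. For $l\ge1$ we have $0<\Theta_l<\Theta_0\le\pi$. Multiply (5) by $e^{i\Theta_0/2}$ and take real parts:
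$$\sum_l|P_l(z)|\cos\big(\tfrac12\Theta_0-\Theta_l\big)\,\|\varphi_l\|_{L^2}^2=0.$$
The coefficients are nonnegative, and positive for $l\ge1$. Again $\varphi$ is constant.

In both cases $\varphi=0$, because $\varphi$ vanishes almost everywhere outside $\omega$. ∎

*Proof of Theorem 1(1).* We follow Kondrat'ev's method [8]. Put
$$|\varphi|_{\tau,\pm}^2=\sum_l(1+l+|\tau|)^{\pm2m}\|\varphi_l\|_{L^2}^2.$$
For $0\le s\le b+1$ and large $|\tau|$, we have $\operatorname{Re}P_l(s+i\tau)\ge c(1+l+|\tau|)^{2m}$ for all $l$, so the Lax–Milgram lemma applies. For bounded $\tau$, use Proposition 5 and the openness of invertibility. We obtain $\sigma>\sigma_*$ such that $S(z)$ exists throughout $0\le\operatorname{Re}z\le\sigma$ and satisfies
$$|S(s+i\tau)g|_{\tau,+}\le C|g|_{\tau,-}.\tag{6}$$

Choose $\chi\in C_c^\infty(B_1)$ with $\chi=1$ near $0$ and $\chi f=0$. In $K_\omega$ we have $(-\Delta)^m(\chi u)=g_0$, where $g_0=[(-\Delta)^m,\chi]u\in H^{-m}(\mathbb R^n)$ is supported in an annulus. Set
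$$v(t,\theta)=e^{bt}(\chi u)(e^t\theta),\qquad g(t,\theta)=e^{(b+2m)t}g_0(e^t\theta).$$
Then $v\in H_0^m(\mathbb R\times\omega)$ by Hardy's inequality, and $\mathcal P(\partial_t)v=g$ in $\mathbb R\times\omega$.

Since $g$ has compact support, $\hat g(z)=\int e^{-zt}g\,dt$ is entire, and $\int|\hat g(s+i\tau)|^2_{\tau,-}d\tau$ is bounded for $0\le s\le\sigma$. Also $\hat v(i\tau)=S(i\tau)\hat g(i\tau)$ for almost every $\tau$. By (6), $\hat v$ extends holomorphically to the strip, with bounded $L^2$ norms on vertical lines. The Paley–Wiener theorem gives $e^{-\sigma t}v\in L^2$, that is,
$$\int|\chi u|^2|x|^{-2\sigma-2m}dx<\infty.$$
Hence $\|u\|_r\le Cr^{\sigma-b}$. Local estimates at smooth boundaries [1], applied on rescaled annuli, give $|u(x)|\le C|x|^{\sigma-b}$ near $0$. Away from $0$, $u$ is bounded. Take $\delta=\sigma-\sigma_*$. ∎

## 4. From potentials to singular solutions

Let $d=\dim M$. The manifold $M$ has a conformal chart whose domain $O$ has full measure. For the sphere it is stereographic projection. In the other case it is $(t,\theta)\mapsto e^t\theta$ on $|t|<T/2$. Call $\omega$ *perforated* if its complement is a finite, nonempty, disjoint union of closed balls in this chart. On the sphere these balls are spherical caps.

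**Proposition 6.** Let $d>2m$, and let $V\ge0$ be continuous on $M$ and not identically zero. Suppose $\mathcal P(z_0)\varphi+V\varphi=0$ has a nonzero solution in $H$. Then there are perforated sets with exponents arbitrarily close to $z_0$.

The proof uses two lemmas. The first is an operator form of Hurwitz's theorem; compare [7].

**Lemma 7.** Let $\|Q_k\|\le1$ and $Q_k\to Q$ in the weak operator topology of $H$. If $I+QA(z_0)$ is not invertible, then for every $\varepsilon>0$ and all large $k$, the operator $I+Q_kA(z)$ is not invertible for some $z$ with $|z-z_0|\le\varepsilon$.

*Proof.* By (4), we may instead consider $F_k(z)=I+RQ_kR\,L(z)$ and $F(z)=I+RQR\,L(z)$. Since $R$ is compact, $F_k\to F$ in norm, locally uniformly in $z$.

As $F(0)=I$, the analytic Fredholm theorem shows that $F$ is invertible outside a discrete set. After decreasing $\varepsilon$, the inverses $F_k^{-1}$ are uniformly bounded on $|z-z_0|=\varepsilon$ for large $k$. Suppose infinitely many $F_k$ were invertible on the whole disc. The maximum principle would bound their inverses at $z_0$, so $F(z_0)$ would be invertible. ∎

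For the second lemma we work in $\mathbb R^d$, $d>2m$. For compact $F$ put
$$\operatorname{cap}_mF=\inf\{E(W):W\in C_c^\infty,\ W=1\text{ near }F\},$$
and let $\kappa=\operatorname{cap}_m\overline{B_1}>0$. Given $0\le q\in C_c(\mathbb R^d)$ and $h>0$, let $F_h$ be the union of the closed balls with centres $x\in h\mathbb Z^d$, $q(x)>0$, and radii $r_x$ given by
$$\kappa\,r_x^{d-2m}=h^dq(x).$$
Then $\max r_x=o(h)$, so the balls are disjoint for small $h$.

**Lemma 8.** As $h\to0$, the following hold.

(a) For each $\eta>0$ there are $Z_h\in C_c^\infty$, equal to $1$ near $F_h$ and supported within distance $o(1)$ of $\operatorname{supp}q$, such that $Z_h\rightharpoonup0$ in $H^m$ and
$$\limsup E(uZ_h)\le(1+\eta)\int q|u|^2\quad\text{for all smooth }u.$$

(b) If $u_h\rightharpoonup u$ in $\dot H^m$ and $u_h=0$ almost everywhere on $F_h$, then
$$\liminf E(u_h-u)\ge\int q|u|^2.$$

*Proof.* (a) Take $W\in C_c^\infty$ with $W=1$ near $\overline{B_1}$ and $E(W)\le(1+\eta)\kappa$. Put $Z_h=\sum_xW((\cdot-x)/r_x)$. For small $h$ the summands have disjoint supports. Thus $\int|\nabla^jZ_h|^2=C_j\sum_x r_x^{d-2j}$, which is bounded for $j=m$ and tends to zero for $j<m$. By Leibniz's rule,
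$$E(uZ_h)=E(W)\sum_xr_x^{d-2m}|u(x)|^2+o(1)\longrightarrow\frac{E(W)}\kappa\int q|u|^2.$$

(b) Let $\|\cdot\|_*$ be the norm dual to $E^{1/2}$. For $\nu\in C_c$,
$$\|\nu\|_*^2=\gamma\iint|y-y'|^{2m-d}\,\nu(y)\overline{\nu(y')}\,dy\,dy',$$
with a constant $\gamma>0$.

Let $U$ be the capacitary potential of $\overline{B_1}$. The distribution $(-\Delta)^mU/\kappa$ is supported in $\overline{B_1}$, has total mass $1$, and has squared norm $1/\kappa$. Shrinking it slightly and mollifying gives a real $\rho\in C_c^\infty(B_1)$ with $\int\rho=1$ and $\kappa\|\rho\|_*^2\le1+\eta$.

For $g\in C_c^\infty$ set
$$\mu_h=\sum_xh^dq(x)g(x)\rho_x,\qquad\rho_x=r_x^{-d}\rho((\cdot-x)/r_x).$$
Since $\|\rho_x\|_*^2=r_x^{2m-d}\|\rho\|_*^2$, the diagonal terms of $\|\mu_h\|_*^2$ sum to $\kappa\|\rho\|_*^2\int q|g|^2+o(1)$. For $x\ne x'$, the inner product of $\rho_x$ and $\rho_{x'}$ is $\gamma|x-x'|^{2m-d}(1+o(1))$ uniformly, because $r_x=o(h)$. This kernel is locally integrable, so the off-diagonal terms form a Riemann sum tending to $\|qg\|_*^2$.

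Thus $\mu_h$ is bounded in $\|\cdot\|_*$. It tends to $qg$ as a distribution, hence weakly. Therefore
$$\lim\|\mu_h-qg\|_*^2\le(1+\eta)\int q|g|^2.$$
Since $\int\mu_hu_h=0$, we also have $\int(\mu_h-qg)(u_h-u)\to-\int qgu$. Hence
$$\Big|\int qgu\Big|^2\le(1+\eta)\int q|g|^2\cdot\liminf E(u_h-u).$$
Let $\eta\to0$, and let $g\to\bar u$ in $L^2(q\,dy)$. ∎

*Proof of Proposition 6.* Put $Q_V=(I+\mathcal P(0)^{-1}V)^{-1}$. For $g\in H$, the function $Q_Vg$ is the unique minimiser of
$$\mathcal J(\psi)=\|g-\psi\|_H^2+\int_MV|\psi|^2.$$
The hypothesis says that $(I+Q_VA(z_0))\varphi=0$. By Lemma 7, it suffices to show that $Q_V$ is a weak limit of projections $\Pi_\omega$ with $\omega$ perforated.

Suppose first that $\operatorname{supp}V\subset O$. Write the metric in the chart as $J^2|dy|^2$, and put $q=J^{2m}V$ and $\omega_h=M\setminus F_h$. Let $w_h\rightharpoonup0$ in $H$. Its derivatives of order below $m$ tend to zero in $L^2$, so only principal parts matter:
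$$\|w_h\|_H^2=\int_M|\nabla^mw_h|^2+o(1),\qquad E(J^{d/2-m}\chi w_h)=\int_M\chi^2|\nabla^mw_h|^2+o(1).$$
Here $\chi\in C_c^\infty(O)$, $0\le\chi\le1$, and $\chi=1$ near $\operatorname{supp}V$. Also $\int q|J^{d/2-m}\psi|^2dy=\int_MV|\psi|^2$. Both parts of Lemma 8 therefore hold on $M$, with $\|\cdot\|_H^2$ and $V$ in place of $E$ and $q$.

Let $g_h=\Pi_{\omega_h}g$ converge weakly to $g_0$ along a subsequence. For smooth $\psi$, we have $\psi(1-Z_h)\in H_0^m(\omega_h)$. Parts (b) and (a) give
$$\mathcal J(g_0)\le\liminf\|g-g_h\|_H^2\le\limsup\|g-\psi+\psi Z_h\|_H^2\le\mathcal J(\psi)+\eta\int_MV|\psi|^2.$$
Since $\eta$ and $\psi$ are arbitrary, $g_0=Q_Vg$. Thus $\Pi_{\omega_h}\to Q_V$ weakly.

For general $V$, take $0\le V_i\in C_c(O)$ increasing to $V$ on $O$. Then $Q_{V_i}\to Q_V$ strongly. The weak operator topology is metrisable on bounded sets, so a diagonal argument finishes the proof. ∎

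Next we show that an exponent is always seen by some compactly supported $f$.

**Lemma 9.** Let $\omega\subset M$ have an exponent $z$ with $\sigma=\operatorname{Re}z>0$. Let $\Omega$ be bounded and open, with $\Omega\cap B_1=K_\omega\cap B_1$. Then for some $f\ge0$ the solution of (1) satisfies $\|u\|_s\ge cs^{\sigma-b}$ for all small $s$.

*Proof.* Take an eigenfunction $\varphi$ for the exponent $-z$, and put $\zeta_0=r^{-z-b}\varphi$. Let $\chi\in C_c^\infty(B_1)$ equal $1$ near $0$. Let $w\in H_0^m(\Omega)$ solve $(-\Delta)^mw=[(-\Delta)^m,\chi]\zeta_0$. Then $\zeta=\chi\zeta_0-w$ is polyharmonic in $\Omega$.

We have $\zeta\not\equiv0$, because $|x|^{-m}w\in L^2$ while $|x|^{-m}\chi\zeta_0\notin L^2$. Choose $0\le f\in C_c^\infty(\Omega)$ with $\int f\zeta\ne0$.

Let $\eta_s=\eta(\cdot/s)$, where $\eta$ is smooth, vanishes on $B_1$, and equals $1$ outside $B_2$. Test the equation for $u$ with $\eta_s\zeta$, and the equation for $\zeta$ with $\eta_su$. For small $s$ this gives
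$$\int f\zeta=E(u,\eta_s\zeta)-E(\eta_su,\zeta).$$
The two integrands cancel outside $s\le|x|\le2s$. Writing $D_s(v)^2=\sum_{j\le m}s^{2j-n}\int_{s<|x|<2s}|\nabla^jv|^2$, we obtain
$$0<\Big|\int f\zeta\Big|\le Cs^{2b}D_s(u)D_s(\zeta).$$
Scaling gives $D_s(\zeta_0)\le Cs^{-\sigma-b}$. Hardy's inequality gives $D_s(w)\le Cs^{-b}$, and Caccioppoli's inequality gives $D_s(u)\le C\|u\|_{4s}$. The claim follows. ∎

## 5. Completion of Theorem 1

*Part 3.* Put $k=n-2m$. Then
$$\Theta(b,\tau)=\sum_{j=0}^{m-1}\int_{2j}^{2j+k}\frac{\tau\,ds}{\tau^2+s^2},$$
which increases with both $k$ and $m$. The integrand has total mass $\pi/2$ on $(0,\infty)$.

If $m\le2$ or $k\le4$, almost every $s$ lies in at most two of the intervals. Hence $\Theta(b,\tau)<\pi$ and $\alpha=0$.

If $k=5$, the covering multiplicity on $[4,2m]$ alternates between $3$ and $2$ on unit intervals. Letting $m\to\infty$ and then $\tau\to\infty$ gives the limit $5\pi/4$. Hence $\alpha>0$ for large $m$.

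If $m=3$, then $0<\Theta(b,\tau)<3\pi/2$. So $\Theta(b,\tau)>\pi$ exactly when $\operatorname{Im}P_0(b+i\tau)>0$. Expanding $P_0(b+i\tau)=\prod_{j=0}^2(2j-i\tau)(k+2j+i\tau)$ gives
$$\operatorname{Im}P_0(b+i\tau)=-k\tau\big[3\tau^4-(k^2-12k-40)\tau^2+8(k+2)(k+4)\big].$$
For $k=24$ the bracket is $3\tau^4-248\tau^2+5824$, which is positive because $248^2<12\cdot5824$. For $k=25$ and $\tau=7$ it equals $-498$. Hence $N(3)=31$. Monotonicity in $k$ and $m$ gives the other assertions about $N(m)$.

Finally, for $0\le\sigma\le a$,
$$\sup_{\tau>0}\arctan\frac{2\sigma\tau}{a^2-\sigma^2+\tau^2}=\arcsin\frac\sigma a.$$
Comparing every term of (2) with the first and last terms gives
$$m\arcsin\frac{\sigma}{b+2m-2}\le\sup_\tau\Theta(\sigma,\tau)\le m\arcsin\frac\sigma b.$$
This proves the bounds on $\sigma_*$.

*Part 2.* Since $\sigma_*<b-\beta<b$, there is $\tau>0$ with $\Theta(b-\beta,\tau)>\pi$. Choose $\sigma_0\in(0,b-\beta)$ with $\Theta(\sigma_0,\tau)=\pi$, and put $z_0=\sigma_0+i\tau$. Then $P_0(z_0)=-c$ with $c>0$, so
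$$(\mathcal P(z_0)+c)\,1=0\quad\text{on }S^{n-1}.$$
By part 3, $n-1>2m$. Proposition 6 gives a set $\omega$, the sphere minus finitely many disjoint closed caps, with an exponent $z$ satisfying $0<\operatorname{Re}z<b-\beta$. Truncate $K_\omega$ and round its edges to obtain a conical domain. By Lemma 9, it has blow-up of order $\beta$. ∎

## 6. Lipschitz domains

Adding one variable turns a perforated set into a limit of Lipschitz graph domains.

**Lemma 10.** Suppose a perforated set $\omega\subset M$ has an exponent $z$ with $0<\operatorname{Re}z<b-\beta$, where $\beta>0$. Then some bounded Lipschitz domain in $\mathbb R^{n+1}$, smooth except at $0$, has blow-up of order $\beta$. If $M=S^{n-1}$, this domain is conical.

*Proof.* Primes denote objects in dimension $n+1$ for the same group $\mathcal G$, so $b'=b+\frac12$. Let $\omega'\subset M'$ correspond to $K_\omega\times\mathbb R$.

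Let $U=r^{z-b}\varphi$, where $\varphi$ is an eigenfunction. Cutting $U$ off at radius $s$ changes it by $O(s^{\operatorname{Re}z})$ in $H^m$. Hence $\chi U\in H^m_0(K_\omega)$ for every $\chi\in C_c^\infty(\mathbb R^n)$. The function $(x,y)\mapsto U(x)$ has the same property for $K_\omega\times\mathbb R$ and is polyharmonic there.

The invariant function $|(x,y)|^{b-z}U(x)$ therefore belongs to $H_0^m(\omega')$. Indeed, multiply it by a radial cutoff supported in an annulus, approximate by test functions, and integrate over $\mathcal G$. Thus $z+\frac12$ is an exponent of $\omega'$.

Choose $\psi_0\in C^\infty(M)$ negative on $\omega$ and positive outside $\overline\omega$. Then $\psi(x)=|x|\psi_0(x)$ is Lipschitz on $\mathbb R^n$ and smooth away from $0$. The graph domains $\{y>k\psi(x)\}$, $k\in\mathbb N$, are $\mathcal G$-invariant and define sets $\omega_k\subset M'$. We claim that $\Pi_{\omega_k}\to\Pi_{\omega'}$ weakly.

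Let $v$ be a weak limit point of $\Pi_{\omega_k}g$. Every compact subset of $\omega'$ eventually lies in $\omega_k$, so $g-v\perp H_0^m(\omega')$. Every compact subset of $\{\psi>0\}$ eventually misses $\omega_k$, so $v=0$ almost everywhere outside $\omega'$.

The boundary of $\omega'$ is smooth outside the image of the axis $\{x=0\}$, which has codimension $n>2m$ in $M'$. Let $\eta_s$ be a standard cutoff vanishing within distance $s$ of this image. Then $\eta_sv\in H_0^m(\omega')$, and $\eta_sv\to v$ by Hardy's inequality in the transverse variables. Hence $v=\Pi_{\omega'}g$, proving the claim.

By Lemma 7, some $\omega_k$ has an exponent $z'$ with $0<\operatorname{Re}z'<b'-\beta$. Truncate the graph domain, round its edges, and apply Lemma 9. ∎

The sets constructed in Section 5, taken in dimension $n-1$, now give the conical statement of Theorem 2.

For the other statement we use, as Li does [11], the potential
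$$\Phi(x)=\frac1{|S^{n-1}|}\int_{S^{n-1}}|x-\theta|^{2m-n}d\theta.$$
It is continuous, and $\Phi(0)=1$. A beta integral gives its value on the unit sphere:
$$I_{m,n}=\frac{\Gamma(n/2)\,\Gamma(2m-1)}{\Gamma(m)\,\Gamma(n/2+m-1)}.$$
For $m\ge2$ this decreases in $n$. Moreover,
$$I_{2,n}=\frac4n,\qquad I_{3,9}=\frac{16}{33},\qquad\frac{I_{m+1,2m+5}}{I_{m,2m+3}}=\frac{16m^2+16m-12}{16m^2+16m+3}<1.$$
Thus, as observed in [11],
$$I_{m,n}<\tfrac12\quad\text{if }m=2,\ n\ge9,\quad\text{or if }m\ge3,\ n\ge2m+3.\tag{7}$$

Let $\Phi_\varepsilon(x)$ be the average of $\Phi(x/s)$ against a smooth probability density supported in $|s-1|<\varepsilon$. It has these properties:

- $\Phi_\varepsilon(0)=1$ and $|\Phi_\varepsilon(x)|\le C(1+|x|)^{-2b}$.
- $\nu_\varepsilon=(-\Delta)^m\Phi_\varepsilon$ is smooth, nonnegative, and supported in $\Sigma_\varepsilon=\{||x|-1|\le\varepsilon\}$.
- $\max_{\Sigma_\varepsilon}\Phi_\varepsilon\to I_{m,n}$ as $\varepsilon\to0$.

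*Proof of Theorem 2.* We work in a dimension $n$ covered by (7) and construct the domain in $\mathbb R^{n+1}$. Choose $\varepsilon$ small and $w\in(-1,0)$ close to $-1$, so that
$$\Phi_\varepsilon+\frac w{1-w}<0\quad\text{on }\Sigma_\varepsilon.$$
For large $T$, the series
$$U(x)=\sum_{j\in\mathbb Z}w^j\,\Phi_\varepsilon(e^{-jT}x)$$
converges locally uniformly away from $0$, and $U(e^Tx)=wU(x)$. As $T\to\infty$, it tends uniformly on $\Sigma_\varepsilon$ to $\Phi_\varepsilon+w/(1-w)$. Fix $T$ so large that $U<0$ on $\Sigma_\varepsilon$ and $|w|e^{bT}>1$.

On the annulus $e^{-T/2}\le|x|\le e^{T/2}$, set $V=-|x|^{2m}\nu_\varepsilon/U$ in $\Sigma_\varepsilon$ and $V=0$ elsewhere. Extend $V$ invariantly under $x\mapsto e^Tx$. Then $V\ge0$ is smooth, and $(-\Delta)^mU+|x|^{-2m}VU=0$ away from $0$.

Put $z_0=b+(\log|w|+i\pi)/T$, so that $0<\operatorname{Re}z_0<b$. The function $\varphi=r^{b-z_0}U$ is invariant and solves $\mathcal P(z_0)\varphi+V\varphi=0$. Proposition 6 and Lemma 10 finish the proof. ∎

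*Proof of Corollary 3.* Suppose the supremum is finite. For large $\mu$, the resolvent $(\mathcal L+\mu)^{-1}$ is then bounded on $L^p$. By Sobolev's inequality it also maps $L^2$ to $L^{n/b}$. Our examples have $\beta<b$, so $n/b<p$. By interpolation, for $2\le q<p$ the resolvent maps $L^q$ to $L^{\tilde q}$, where
$$\frac1{\tilde q}-\frac1p=\vartheta\Big(\frac1q-\frac1p\Big),\qquad\vartheta=\frac{b/n-1/p}{1/2-1/p}\in(0,1).$$
Iterating in $u=(\mathcal L+\mu)^{-1}(f+\mu u)$ gives $u\in L^q$ for all $q<p$. This contradicts blow-up of order $\beta$. A Gaussian bound would make the supremum finite for every $p$. ∎

## 7. Wiener's test in dimension eight

Let $m=2$ and $n=8$, so $I_{2,8}=\frac12$. We adapt Li's iteration [11]. Each layer of holes now multiplies the solution by a factor close to $-1$. With summable errors, this prevents decay.

*Proof of Theorem 4.*

**Step 1: one layer.** Fix $\chi\in C_c^\infty(B_3)$ equal to $1$ on $B_2$. For compact $F\subset B_2\setminus\overline{B_{1/2}}$, let $\Pi^F$ be the orthogonal projection of $\dot H^2$ onto the closure of $C_c^\infty(\mathbb R^8\setminus F)$. The capacitary potential $U_F=\chi-\Pi^F\chi$ is biharmonic in $B_{1/2}$. Interior estimates and Hardy's inequality give
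$$|U_F(0)|^2\le CE(U_F)=C\operatorname{cap}_2F.\tag{8}$$

Given $0<a<2$, choose $\varepsilon<\frac14$ so that $U=a\Phi_\varepsilon<1$ on $\Sigma_\varepsilon$. Put $q=a\nu_\varepsilon/(1-U)$ on $\Sigma_\varepsilon$ and $q=0$ elsewhere. Then $q\ge0$ and $\Delta^2U=q(1-U)$. Hence $\chi-U$ minimises $E(\chi-v)+\int q|v|^2$ over $v\in\dot H^2$.

The minimisation argument in the proof of Proposition 6, applied directly in $\dot H^2$, gives $U_{F_h}\rightharpoonup U$. Thus $U_{F_h}(0)\to a$. We can therefore choose sets $X_j\subset B_2\setminus\overline{B_{1/2}}$, each a finite disjoint union of closed balls, with
$$|U_{X_j}(0)-2|<4^{-j}.$$
By (8), $\operatorname{cap}_2X_j\ge c>0$.

**Step 2: inserting a layer.** Let $\Omega_0=B_4$ and $r_0=1$. Choose $0\le f\in C_c^\infty(B_4\setminus\overline{B_3})$ whose solution satisfies $u_0(0)=1$. This is possible because the Green function of a ball is positive [3].

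Put $\Omega_j=\Omega_{j-1}\setminus r_jX_j$, with $r_j<r_{j-1}/8$ to be chosen. The solution $u_j$ in $\Omega_j$ is the orthogonal projection of $u_{j-1}$ onto $H_0^2(\Omega_j)$. Writing $r=r_j$, we get
$$(u_{j-1}-u_j)(r\,\cdot)=(I-\Pi_r)\big(\chi\,u_{j-1}(r\,\cdot)\big),$$
where $\Pi_r$ projects onto $H_0^2(r^{-1}\Omega_{j-1}\setminus X_j)$.

These spaces lie in the range of $\Pi^{X_j}$, and for small $r$ they contain any given test function supported off $X_j$. Hence $\Pi_r\to\Pi^{X_j}$ strongly as $r\to0$. The right side therefore tends to $u_{j-1}(0)U_{X_j}$ in $\dot H^2$. It follows that, as $r_j\to0$,
$$u_j(0)\to\big(1-U_{X_j}(0)\big)u_{j-1}(0),\qquad\|u_j-u_{j-1}\|_{H^2}\to0.$$

**Step 3: iteration.** We choose radii $r_j$ and balls $D_j$ inductively. Take $r_j$ so small that:

- $|u_j(0)|\ge(1-4^{-j})|u_{j-1}(0)|$;
- for each $1\le i<j$, the ball $B_{2r_j}$ misses $D_i$, and $\|u_j-u_{j-1}\|_{H^2}\le4^{-j}|D_i|^{1/2}$.

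The first condition gives $|u_j(0)|\ge\frac23$. Choose a ball $D_j$, with closure in $B_{r_j/2}\setminus\{0\}$, on which $|u_j|>\frac12$.

Let $\Omega=\bigcap_j\Omega_j\setminus\{0\}$, which is a domain. The $u_j$ converge in $H^2$ to a function $u$ lying in every $H_0^2(\Omega_j)$. Cutting off near $0$ and using Hardy's inequality shows that $u\in H_0^2(\Omega)$. Thus $u$ solves (1).

The root mean square of $u$ on $D_j\subset\Omega$ is at least $\frac12-\frac1{12}$. So $u$ does not tend to zero at $0$. On the other hand, $\operatorname{cap}_2(\overline{B_r}\setminus\Omega)\ge cr_j^4$ for $2r_j\le r\le4r_j$. Each of these disjoint intervals contributes a fixed positive amount to the Wiener integral, which therefore diverges. ∎
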